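\documentclass[pre,aps]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dn}{\delta\mathbf{n}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Snake instability of ring solitons in an expanding Bose-Einstein condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a ring dark soliton in a two-dimensional condensate released from a harmonic trap, without
assuming that the evolution is axially symmetric. The initial radius $a$ of the cloud, in healing
lengths, is large. Starting from the Gross-Pitaevskii equation, we prove that the Newton equation of
Kamchatnov, Suleimanov, and Tsoy gives the radius of a symmetric ring at all times with an error of
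the order of the soliton's width. We then prove that linear perturbations grow during the entire
expansion by a factor of at most $\exp[aG+o(a)]$, where $G$ is an integral along the Newton
trajectory. This exponent is exact for every ring that does not pass through an inner turning point.
For the nonlinear equation we bound from both sides the noise level below which the ring survives
forever. For an explicit family of deep rings the two bounds coincide, and the threshold is
$\exp[-aG+o(a)]$.
\end{abstract}

\maketitle

\section{Introduction}

Dark solitons closed into a ring were introduced in nonlinear optics \cite{ky} and later predicted
\cite{theo} and observed \cite{tamura} in Bose-Einstein condensates. A thin ring behaves as a
particle, as does a straight soliton on a smooth background \cite{ba}, and its equation of motion in
a condensate at rest was found in Refs.~\cite{kk,mss}. Kamchatnov, Suleimanov, and Tsoy \cite{kst}
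extended this equation to axially symmetric flows and solved it for a cloud released from a trap.
Their theory rests on two assumptions. The first, which they tested numerically, is that the soliton
remains a Hamiltonian particle. The second is that the snake instability has not yet developed, and
it confines the theory to an initial stage of unknown duration.

The snake instability of a straight soliton of the Gross-Pitaevskii (GP) equation was established by
Kuznetsov and Turitsyn \cite{kt}. Rigorous methods for linear and nonlinear instability of straight
solitons were developed in Refs.~\cite{rt1,rt2}, and accurate expansions of the growth rate are given
in Ref.~\cite{ga}. Curved solitons have been treated by long-wave contour equations
\cite{mss,kev,contour}, which yield, in particular, the low modes of a stationary ring in a trap
\cite{kev}. These equations do not describe the fastest modes, whose wavelength is comparable with
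the soliton's width. Rings of small amplitude were studied by means of the cylindrical
Kadomtsev-Petviashvili equation \cite{krech,hzgs}. As for the particle picture, the closest rigorous
result known to us is due to Holmer and Malik \cite{hm}. They justified the Hamilton equations, and
found the weak limit of the emitted sound, for a one-dimensional gray soliton in a prescribed field
coupled to the momentum density. Their soliton must stay away from the black limit, whereas a ring
becomes black at each turning point. A ring also sends sound toward the edge of the cloud and toward
its center, where the sound is focused.

In this paper we remove both assumptions of Ref.~\cite{kst} for a large expanding cloud. Section~II
contains the necessary properties of straight solitons. In Sec.~III we prove the Newton equation for
all times, Eq.~(\ref{res1}). In Sec.~IV we find the total amplification of azimuthal perturbations,
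Eqs.~(\ref{upper}), (\ref{res2}), and (\ref{res3}). In Sec.~V we determine how much noise the ring
can withstand, Eqs.~(\ref{survive}) and (\ref{break}). All results are analytical.

\section{Lens transformation and instability of a straight soliton}

Let $a=1/\eps$ be the initial radius of the cloud in the units of Ref.~\cite{kst}. After division of
lengths and time by $a$, the free expansion is governed by
\begin{equation}\label{gp}
 i\eps\psi_t+\tfrac12\eps^2\Delta\psi-|\psi|^2\psi=0 .
\end{equation}
The lens transformation \cite{talanov,kss}
\begin{equation}\label{lens}
 \psi(\mathbf r,t)=\frac1b\,\Psi\Big(\frac{\mathbf r}{b},\tau\Big)
 \exp\Big(\frac{i\dot b r^2}{2\eps b}-\frac{i\tau}{\eps}\Big),\qquad
 b=\sqrt{1+2t^2},\qquad \tau=\frac{\arctan(\sqrt2\,t)}{\sqrt2},
\end{equation}
preserves the $L^2$ norm and maps $0\le t<\infty$ onto $0\le\tau<T=\pi/(2\sqrt2)$. It gives
\begin{equation}\label{trap}
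 i\eps\Psi_\tau+\tfrac12\eps^2\Delta\Psi+(\rho-|\Psi|^2)\Psi=0,\qquad \rho(r)=1-r^2 ,
\end{equation}
with the conserved energy
$E=\int[\frac12\eps^2|\nabla\Psi|^2+\frac12(|\Psi|^2-\rho_+)^2+(r^2-1)_+|\Psi|^2]\,d^2r$.
Let $\eta(r)>0$ be the ground state of Eq.~(\ref{trap}). By Proposition~2.1 of Ref.~\cite{im},
\begin{equation}\label{gs}
 E(\eta)=O(\eps^2|\ln\eps|),\qquad
 \|\eta-\sqrt\rho\|_{C^1(r\le r_*)}=O(\eps^2)\quad\text{for every }r_*<1 .
\end{equation}

We label a soliton by $p=(W,c)$, where $W$ is its radius and $c$ its Mach number. With
$\rho=\rho(W)$ and $\nu=\sqrt{1-c^2}$, its velocity is $V=\sqrt\rho\,c$, and its profile, momentum,
and energy are
\begin{equation}\label{sol}
 \Phi_p(y)=f(y)+ic,\quad f=\nu\tanh(\sqrt\rho\,\nu y),\quad
 P=2(\arccos c-c\nu),\quad H=\tfrac43W\rho^{3/2}\nu^3 .
\end{equation}
Put $q(r)=r\rho(r)$ and regard $H$ as a function of $W$ and $P$. The system
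\begin{equation}\label{ham}
 \frac{dW}{d\tau}=\frac{H_P}{q(W)}=V,\qquad \frac{dP}{d\tau}=-\frac{H_W}{q(W)}
\end{equation}
is equivalent to $3WW''=1-4W^2-W'^2$. This is the Newton equation of Ref.~\cite{kst} for the radius
$R(t)=bW$. We fix its solution $p(\tau)$ with $W(0)=R_0>0$, $W'(0)=V_0$, and $R_0^2+V_0^2<1$. Since
$H$ is conserved, $p(\tau)$ stays in a compact subset of $(0,1)\times(-1,1)$. By the symmetric ring
we mean the exact solution $\Psi_0$ of Eq.~(\ref{trap}) with the smooth initial data
\begin{equation}\label{data}
 \Psi_0(r,0)=\eta(r)\,\Phi_{p(0)}\Big(\frac{r^2-R_0^2}{2\eps R_0}\Big).
\end{equation}
The corresponding solution of Eq.~(\ref{gp}) is denoted by $\psi_0$.

We write $z\cdot\tilde z=\mathrm{Re}(\bar z\tilde z)$ and $\la z,\tilde z\ra=\int z\cdot\tilde z$.
In the fast time $s=\tau/\eps$, a perturbation of a straight soliton with transverse wave number $k$
obeys
\begin{equation}\label{line}
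 iz_s=(L+\tfrac12k^2)z,\qquad
 Lz=-\tfrac12z''+iVz'+\rho(|\Phi|^2-1)z+2\rho(\Phi\cdot z)\Phi .
\end{equation}
By scaling we may take $\rho=1$, so that $f'=\nu^2-f^2$. For $z=z_1+iz_2$, integration by parts gives
\begin{equation}\label{squares}
 \la Lz,z\ra=\tfrac12\int\Xi^2dy+\int(\tfrac12z_2'^2-f'z_2^2)\,dy,\qquad \Xi=z_1'+2\Phi\cdot z .
\end{equation}
If $z_2$ is expanded in normalized Legendre polynomials of $\tanh\nu y$, the last integral becomes
$\frac\nu2\sum_l[l(l+1)-2]z_{2,l}^2$. Therefore
\begin{equation}\label{neg}
 \la Lz,z\ra\ge-\la z,if'\ra^2/(2\nu).
\end{equation}
Moreover, we have
\begin{equation}\label{coer}
 \int\big[|z'|^2+(\Phi\cdot z)^2+f'|z|^2\big]dy\le C\la Lz,z\ra
 \quad\text{if}\quad \la z,if'\ra=\la z,f'\ra=\la z,iff'\ra=0 .
\end{equation}
Indeed, the terms with $l=0,1$ are then absent, so the form controls $\|\Xi\|$ and $\|z_2'\|$, and
hence $\sup|z_2|/(1+|y|)^{1/2}$. Next we use the equations
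\[
 z_1'+2fz_1=\Xi-2cz_2,\qquad (\Phi\cdot z)'+2f\,\Phi\cdot z=f\Xi+f'z_1+cz_2' .
\]
Their homogeneous solution is $f'$, and their Green function for integration from $y=0$ is bounded
by $4e^{-2\nu|y-y'|}$. The first equation and $\la z,f'\ra=0$ give the same pointwise bound for
$z_1$. The second then bounds $\|\Phi\cdot z\|$, and thus $\|z_1'\|$.

By Eq.~(\ref{neg}), $L$ has at most one negative direction. Substitution shows that
$[i-6c\nu\tanh\nu y/(k_c^2+3\nu^2)]/\cosh\nu y$ is an eigenfunction with eigenvalue $-k_c^2/2$.
Here $k_c$ is the cutoff of Ref.~\cite{kt}, which for general $\rho$ is the positive root of
\begin{equation}\label{kc}
 k_c^4+2(\rho+V^2)k_c^2=3(\rho-V^2)^2 .
\end{equation}
Write $z=u+i\tilde u$, where $u$ and $\tilde u$ have odd real parts and even imaginary parts. Then
Eq.~(\ref{line}) reads $u_s=L_2\tilde u$, $\tilde u_s=-L_1u$, with $L_1=L+k^2/2$ and $L_2=-iL_1i$.
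On such functions $L_2\ge k^2/2$ by Eq.~(\ref{neg}). For $0<k<k_c$ we obtain solutions
$e^{\pm\gamma s}e_\pm$, $e_\pm=u\pm i\gamma L_2^{-1}u$, from a quotient of the Vakhitov-Kolokolov
type \cite{vk},
\begin{equation}\label{var}
 \gamma^2=\max_u\frac{-\la L_1u,u\ra}{\la L_2^{-1}u,u\ra}.
\end{equation}
The maximum is attained because $L_1$ is positive up to a term of rank one. We normalize $u$ by
$\la e_+,ie_-\ra=2\gamma\la L_2^{-1}u,u\ra=1$.

The numerator in Eq.~(\ref{var}), divided by $(k_c^2-k^2)/2$, does not increase with $k$, and it
equals $\|u\|^2$ for the lowest eigenfunction. The denominator, multiplied by $k^2/2$, does not
decrease with $k$. Since $L\Phi'=0$, this product lies between $\la u,if'\ra^2/\|f'\|^2$ and
$\|u\|^2$. Using Eq.~(\ref{neg}) and $\|f'\|^2=4\nu^3/3$ as $k\to0$, and restoring $\rho$, we find
\begin{equation}\label{gamma}
 \gamma(k;p)=\tfrac12\,Yk\sqrt{k_c^2-k^2},\qquad
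 1\le Y\le\frac{2\sqrt{\rho-V^2}}{\sqrt3\,k_c},
\end{equation}
where $Y$ does not increase with $k$. We put $\gamma=0$ for $k=0$ and $k\ge k_c$, so that $\gamma$
is continuous.

Let us show that nothing grows faster. Equation~(\ref{line}) conserves the form
$\la(L+k^2/2)z,z\ra$. For $0<k<k_c$ its operator is invertible and has one negative direction. The
form is indefinite on the span of $e_\pm$, so it is coercive on the invariant complement
$\la z,ie_\pm\ra=0$. In the norm $\|z\|_k^2=\|z'\|^2+(1+k^2)\|z\|^2$ this gives
\begin{equation}\label{dich}
 \|z(s)-e^{\gamma s}\la z(0),ie_-\ra e_+\|_k\le C\|z(0)\|_k,\qquad s\ge0,
\end{equation}
uniformly on compact sets of parameters with $\gamma>0$.

For $k\ge k_c$ the form is non-negative, so $z_s$ is bounded in $H^{-1}$ by the Cauchy-Schwarz
inequality. Hence $z$ grows at most linearly in $H^{-1}$ and, by conservation of the form, in $H^1$.
For $k=0$ this argument applies on the invariant hyperplane $\la z,if'\ra=0$ and bounds $z$ modulo
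$\Phi'$. As $L\Phi'=0$, one more integration in $s$ gives a polynomial bound for $z$. It extends to
all data because $z(1)-z(0)$ lies in the hyperplane. Thus, for every $\delta>0$,
\begin{equation}\label{group}
 \|z(s)\|_k\le C_\delta e^{(\gamma+\delta)s}\|z(0)\|_k .
\end{equation}
The constant is uniform in $k\ge0$ and in $p$ along the trajectory. For large $k$ this holds because
the conserved form is equivalent to $\|z\|_k^2$. For bounded $k$ it follows by compactness, since the
norm of the propagator over a fixed time is continuous in the parameters (pass to the frame of the
background). The symmetry $z(y,s)\to-\bar z(-y,-s)$ gives the same estimates backward in time, with
$e_+$ and $e_-$ exchanged.

\section{Newton equation and sound emitted by the ring}

For the stability analysis it is not enough to know the position of the ring. The emitted sound has
energy $E\sim\eps^2$. If this energy were focused within a few healing lengths of $r=0$, it could
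produce a large, and possibly unstable, disturbance there. To exclude this we determine the sound
field up to an energy $o(\eps^2)$.

Put $v=\Psi_0/\eta$, $x=r/\eps$, $n=|v|^2-1$, $j=\mathrm{Im}(\bar vv_x)$, $g=\eta^2$, and
$\kappa=(rg)'/(rg)$. Then
\begin{equation}\label{v}
 iv_s+\tfrac12v_{xx}+\tfrac12\eps\kappa v_x-gnv=0 .
\end{equation}
The energy splits \cite{lm} as $E=E(\eta)+2\pi\eps\cE$, where
$\cE=\frac12\int_0^\infty rg(|v_x|^2+gn^2)\,dx$. Equation~(\ref{v}) implies the balance laws
\begin{equation}\label{bal}
 \begin{split}
 &n_s+j_x=-\eps\kappa j,\qquad j_s+\Pi_x=-\eps(\kappa|v_x|^2+\tfrac12g'n^2),\\
 &\Pi=gn+\tfrac12gn^2+|v_x|^2-\tfrac14n_{xx}-\tfrac14\eps\kappa n_x .
 \end{split}
\end{equation}
Their linear long-wave limit is the acoustic system $\bu_\tau=\sA\bu$, where
$\sA\bu=-\big((qu_2)_r/q,\,(\rho u_1)_r\big)$.

Let $\beta=q(W)V$, and let $\chi$ be a smooth cutoff function of $r-W(\tau)$, equal to one near the
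ring. Since $V^2<\rho(W)$, we can take its support so narrow that
\[
 \sB=\begin{pmatrix}q\rho&-\beta\chi\\-\beta\chi&q\end{pmatrix}
\]
is uniformly equivalent to $\mathrm{diag}(q\rho,q)$. The matrix $\sB$ symmetrizes the principal part
of $\sA$. Hence $\sC=\sB_\tau+\sB\sA+\sA^\dagger\sB$, with the adjoint taken in $L^2(dr)$, is
multiplication by a symmetric matrix, namely
\begin{equation}\label{C}
 \tfrac12\bu\cdot\sC\bu=-(\beta\chi)_\tau u_1u_2-\tfrac12\beta\chi_r(\rho u_1^2+u_2^2)
 +\beta\chi\Big(\frac{q'}{q}u_2^2+\frac{\rho'}2u_1^2\Big).
\end{equation}
Following the treatment of black solitons in Ref.~\cite{bgss}, we use a momentum that remains
defined when $v$ has a zero in the core,
\[
 P(v)=\int(\chi j+\chi_x\arg v)\,dx\pmod{2\pi}.
\]
From Eq.~(\ref{bal}) we get
\begin{equation}\label{dP}
 \frac{dP}{d\tau}=\int\Big\{-\chi(\kappa|v_x|^2+\tfrac12g'n^2)+\chi_\tau\frac{nj}{1+n}
 +\chi_r[\Pi+(\arg v)_s]\Big\}dx .
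\end{equation}
Here $(\arg v)_s=(n_{xx}+\eps\kappa n_x-2|v_x|^2)/[4(1+n)]-gn$, so the linear terms in the square
bracket of Eq.~(\ref{dP}) cancel. After integration by parts, its quadratic part is
$(gn^2+j^2)/2+3n_x^2/8$, up to terms with a factor $\eps$.

\subsection{Parameters of the soliton}

We define $c_\eps$ by $P(v)=P(c_\eps)$, and then $X$, $\vartheta$, and $z$ by
\begin{equation}\label{mod}
 v=e^{i\vartheta}(\Phi_{p_\eps}+z)(y),\quad y=x-X,\quad p_\eps=(\eps X,c_\eps),\qquad
 \la z,f'\ra=\la z,iff'\ra=0 .
\end{equation}
The implicit function theorem applies, because the matrix of pairings of $\Phi',i\Phi$ with
$f',iff'$ is triangular and invertible. Let $\dn=(\delta n,\delta j)$ be the deviation of $(n,j)$
from its value for $\Phi_{p_\eps}$.

Far from the core the phase of $v$ need not be close to that of the soliton, so we change the
variable. Let $\chi_1$ be a smooth cutoff, equal to one for $|y|\le1$ and to zero for $|y|\ge2$. Let
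$J\subset(0,1)$ be a compact interval of radii containing the support of $\chi$. For $r\in J$ we put
$Z=\chi_1z+(1-\chi_1)\Phi\ln(1+z/\Phi)$, and we write $Z=\Phi(\alpha+i\theta)$ for $|y|\ge2$. The
distance $d$ to the soliton is defined by
\begin{equation}\label{d}
 d^2=\|Z\|^2_{H^1(|y|<2)}+\int_{|y|>2,\ r\in J}q(\rho\alpha^2+\alpha_y^2+\theta_y^2)\,dx+\cE_{\rm out},
\end{equation}
where $\cE_{\rm out}$ is the part of $\cE$ coming from $r\notin J$. We work under the assumption
\begin{equation}\label{boot}
 d+|p_\eps-p|\le\eps^{2/5},
\end{equation}
which will be recovered at the end. Since $\sup|\alpha|\le C_Jd$, all terms cubic in
$(\alpha,\alpha_y,\theta_y)$ below are $O(d^3)=o(\eps)$. Terms $O(\eps d)$ are also $o(\eps)$.

We call a linear or quadratic functional of $z$ local if its coefficients decay exponentially in
$y$. Such functionals are bounded by $\|z\|_{\rm loc}$ or its square, where
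$\|z\|_{\rm loc}=\|e^{-\nu_0|y|}z\|_{H^1}\le Cd$ with a small fixed $\nu_0$. Their truncation at the
ends of $J$ produces exponentially small errors, which we omit.

Substitution of Eq.~(\ref{mod}) into Eq.~(\ref{v}) gives
\begin{equation}\label{z}
 iz_s=Lz+\vartheta_s\Phi+i(X_s-V)\Phi'
 +\eps\Big[\rho'y(|\Phi|^2-1)\Phi-\tfrac12\kappa\Phi'-i\frac{dp_\eps}{d\tau}\,\partial_p\Phi\Big]+\dots
\end{equation}
The coefficients are taken at $p_\eps$. When tested against a localized function, the omitted terms
are quadratic in $(z,\vartheta_s,X_s-V)$ or of order $\eps d+\eps^2$. By Eq.~(\ref{dP}),
$dc_\eps/d\tau=c'+o(1)$. The two conditions in Eq.~(\ref{mod}) then yield
$\vartheta_s=l_1(z)+\dots$ and $X_s-V=l_2(z)+\dots$, with remainders $O(\eps+\|z\|^2_{\rm loc})$.
The local linear functionals $l_1,l_2$ are determined by the requirement that $i\tilde Lz$ be
orthogonal to $f'$ and $iff'$, where
\[
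 \tilde Lz=Lz+l_1(z)\Phi+il_2(z)\Phi' .
\]
In particular, $dp_\eps/d\tau=p'+o(1)$. Expansion of the relation $P(v)=P(c_\eps)$ gives
\begin{equation}\label{deltaP}
 \delta P(z):=-2\la z,if'\ra=-\int\chi\,\delta n\,\delta j\,dx+O(\|z\|_{\rm loc}^2)+o(\eps).
\end{equation}

Let $h(y)$ be a smooth step rising from $0$ to $1$ on $|y|\le1$. The fluxes through the soliton,
$\int h'(y)\,(j-X_sn,\ \Pi-X_sj)\,dy$, vanish for a straight soliton. Denote by $\mathbf F(z)$ their
part linear in $z$, including the contribution of $l_2$. We claim that every local linear functional
$\Lambda$ has a decomposition
\begin{equation}\label{dec}
 \Lambda(z)=\omega_0\,\delta P(z)+\boldsymbol\omega\cdot\mathbf F(z)+\la\tilde Lz,\xi\ra,
 \qquad \omega_0=\frac{\Lambda(\partial_c\Phi)}{P'(c)},
\end{equation}
up to multiples of the two constraints in Eq.~(\ref{mod}). Here $\xi$ is smooth and decays
exponentially, and $\xi$ and $\boldsymbol\omega$ depend smoothly on the parameters.

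To prove this, note that the characteristic exponents of $Lz=0$ at infinity are
$0,0,\pm2\sqrt\rho\,\nu$. So $L$, and with it $\tilde L$, is a Fredholm operator on functions of small
exponential growth. In this class $Lz=0$ has at most three independent solutions, because their
Wronskian with $\Phi'$ must vanish. Hence $\dim\ker\tilde L\le5$. Five independent elements of the
kernel are obtained by varying the position, the phase, and the Mach number of the soliton, and the
density $n_\infty$ and the velocity $u_\infty$ of its background.

For a traveling wave the fluxes do not depend on $y$. On the kernel we therefore have
$\mathbf F=(u_\infty-Vn_\infty,\ \rho n_\infty-Vu_\infty)$, which is invertible in
$(n_\infty,u_\infty)$. The functional $\delta P$ and the two constraints are independent on the first
three elements. Subtracting a combination of these five functionals, we can make $\Lambda$ vanish on
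$\ker\tilde L$, and the Fredholm alternative provides $\xi$. The dependence on the parameters is
smooth because the dimension of the kernel is constant. Finally, $\mathbf F$ and, by parity, both
constraints vanish on $\partial_c\Phi$, which gives $\omega_0$.

\subsection{Energy balance}

Since $\cE$ is conserved, the excess energy $D=\cE-H(p_\eps)$ satisfies
\begin{equation}\label{dD}
 \frac{dD}{d\tau}=-H_W(X_s-V)-H_P\Big(\frac{dP}{d\tau}+\frac{H_W}{q}\Big).
\end{equation}
We apply Eq.~(\ref{dec}) to the part $\Lambda(z)$ of the right-hand side that is linear in $z$, with
coefficients taken at $p(\tau)$. Adding $\partial_c\Phi$ amounts to changing $c$, so
$\Lambda(\partial_c\Phi)=-H_W\partial_cV+V\partial_cH_W$. By Eq.~(\ref{ham}) this means that
$\omega_0=d\beta/d\tau$. The vector $\boldsymbol\omega(\tau)$ fixes the jump of the sound field across
the ring. We take this field in the form $\eps\bu$, where
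\begin{equation}\label{shelf}
 \bu=\bu^c(r,\tau)+h\,\chi\,\sB(W,\tau)^{-1}\boldsymbol\omega .
\end{equation}
In integrals over $x$ we use $h=h(y)$, and in integrals over $r$ we use its limit, the unit step at
$r=W$. Let $\mathbf f=\bu_\tau-\sA\bu$, calculated without differentiating $h$.

Given $\delta>0$, we can choose a smooth $\bu^c$, supported away from $r=0$ and $r=1$, such that
\begin{equation}\label{approx}
 \|\bu(0)\|+\max_\tau\|\mathbf f(\tau)\|\le\delta,\qquad
 \|\bu\|^2=\int_0^1q(\rho u_1^2+u_2^2)\,dr .
\end{equation}
Indeed, the solution $(0,1/q)$ of $\sA\bu=0$ has infinite norm at each end of the interval. By Weyl's
alternative \cite{weid}, $\sA$ is essentially skew-adjoint on $C_c^\infty(0,1)^2$. The conditions
$\mathbf f=0$, $\bu(0)=0$ form an inhomogeneous Cauchy problem for $\bu^c$ with a source continuous
in $\tau$. After a small change of its data it has a classical solution, and we approximate that
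solution in the graph norm by elements of the core. We choose $J$ to contain the support of $\bu$.

Let $Z^\sharp$ vanish for $|y|\le2$ and have $(2\alpha,\theta_y)=\eps[1-\chi_1(y/2)]\bu$ outside.
Let $\sigma^2$ be the sum of $|p_\eps-p|^2$ and the expression (\ref{d}) with $Z$ replaced by
$Z-Z^\sharp$. Then $\|z\|_{\rm loc}\le C\sigma+O(\eps)$. From now on the constants $C$ and the
constants in $O(\sigma^2)$ are independent of $\delta$ and $J$, whereas the terms $o(\eps)$ may
depend on them. Our Lyapunov functional is
\begin{equation}\label{K}
 K=D-\eps M+\frac\eps2\int\bu\cdot\sB\bu\,dr+|p_\eps-p|^2,\qquad
 M=\int\dn\cdot\sB\bu\,dx+\la iz,\xi\ra .
\end{equation}

We first estimate $K$ itself. For frozen coefficients the soliton is a critical point of
$\cE-H_PP$. Taylor expansion therefore gives $D=Q(Z)+\cE_{\rm out}+o(\eps)$ with a quadratic form
$Q$. Completing the square, we get
\[
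 K=Q(Z-Z^\sharp)+\cE_{\rm out}+|p_\eps-p|^2+o(\eps).
\]
On bounded intervals of $y$, the form $Q$ tends to $q(W)\la LZ,Z\ra$. For $|y|>2$ its density is
$\frac12(2\alpha,\theta_y)\cdot\sB(2\alpha,\theta_y)+\frac12q\alpha_y^2$, up to exponentially decaying
coefficients. We split $(\alpha,\theta_y)$ by a quadratic partition of unity on a large fixed scale
of $y$, which causes an arbitrarily small relative error. The outer part is controlled by positivity
of $\sB$ and the inner part by Eq.~(\ref{coer}). The three constraints hold for $Z-Z^\sharp$ up to
$O(d^2+\eps)$, by Eqs.~(\ref{mod}) and (\ref{deltaP}). Consequently,
\begin{equation}\label{equiv}
 C^{-1}\sigma^2-o(\eps)\le K\le C\sigma^2+o(\eps).
\end{equation}

We now differentiate $K$. The sign $\doteq$ will denote equality up to
$\eps\Theta(\tau)+O(\sigma^2)+o(\eps)$, where $\Theta$ is a continuous function that may depend on
$\bu$ but depends \emph{neither on $\eps$ nor on the solution $v$} satisfying Eq.~(\ref{boot}). Terms
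of order $\eps$ built from the soliton and $\bu$ alone are of this type, since $p_\eps\to p$ and
$dp_\eps/d\tau\to p'$. Local quadratic terms, integrals of $\alpha_y^2$ over the support of $\chi$,
and the errors made by replacing $p_\eps$ with $p$ in local linear terms are $O(\sigma^2)+o(\eps)$.
Equations~(\ref{dD}), (\ref{dP}), and (\ref{C}) give
\[
 \frac{dD}{d\tau}\doteq\Lambda(z)+\frac{d\beta}{d\tau}\int\chi\,\delta n\,\delta j\,dx
 +\frac12\int\dn\cdot\sC\,\dn\,dx
 \doteq\boldsymbol\omega\cdot\mathbf F+\la\tilde Lz,\xi\ra+\frac12\int\dn\cdot\sC\,\dn\,dx ,
\]
where the second step uses Eqs.~(\ref{deltaP}) and (\ref{dec}).

The derivative of $M$ is found from Eqs.~(\ref{bal}) and (\ref{z}). The terms in which $h$ is
differentiated produce the fluxes. In the other terms of the first integral there is a factor
$\eps$, so only their part linear in $\dn$ matters. Thus
\[
 \eps\frac{dM}{d\tau}\doteq\boldsymbol\omega\cdot\mathbf F+\la\tilde Lz,\xi\ra
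 +\eps\int\dn\cdot[(\sB\bu)_\tau+\sA^\dagger\sB\bu]\,dx ,
\]
with $h$ undifferentiated in the bracket. This bracket equals $\sC\bu+\sB\mathbf f$. We also have
$|d(p_\eps-p)/d\tau|\le C\sigma+o(\sqrt\eps)$. Subtracting and completing the square, we obtain
\[
 \frac{dK}{d\tau}\doteq\frac12\int(\dn-\eps\bu)\cdot\sC(\dn-\eps\bu)\,dx
 -\eps\int(\dn-\eps\bu)\cdot\sB\mathbf f\,dx .
\]
By Eq.~(\ref{approx}) and the Cauchy-Schwarz inequality,
\begin{equation}\label{gron}
 \Big|\frac{dK}{d\tau}-\eps\Theta(\tau)\Big|\le C\sigma^2+C\delta^2\eps+o(\eps).
\end{equation}

There is no need to calculate $\Theta$. Take any $\tau_0\in(0,T)$ and consider the auxiliary radial
solution that equals, at $\tau_0$, the soliton $p(\tau_0)$ with the deviation $Z=Z^\sharp$, continued
by constants outside $J$. For this solution $K(\tau_0)=o(\eps)$. By Gronwall's inequality it obeys
Eq.~(\ref{boot}) and has $\sigma^2=O(\eps|\tau-\tau_0|)+o(\eps)$. Since $K\ge-o(\eps)$, integration
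of Eq.~(\ref{gron}) and the limit $\eps\to0$ give
\[
 \int_{\tau_0}^\tau\Theta\,d\tau'+C\delta^2|\tau-\tau_0|+O(|\tau-\tau_0|^2)\ge0
\]
for both signs of $\tau-\tau_0$. Hence $|\Theta|\le C\delta^2$.

For the data (\ref{data}) we have $\sigma^2(0)\le C\delta^2\eps+o(\eps)$, and Gronwall's inequality
now gives
\begin{equation}\label{quiet}
 \cE_{\rm out}\le\sigma^2\le C\delta^2\eps+o(\eps),\qquad d=O(\sqrt\eps),\qquad 0\le\tau\le T .
\end{equation}
This improves Eq.~(\ref{boot}), which is therefore justified by continuity.

It follows that $p_\eps$ satisfies Eqs.~(\ref{ham}) up to local linear functionals of $z$ and terms
$O(\eps)$. By Eq.~(\ref{dec}) and the calculation made for $M$, each such functional equals
$\eps\,d\tilde M/d\tau+O(\eps)$, where
$\tilde M=\int h\chi\,\boldsymbol\omega\cdot\dn\,dx+\la iz,\xi\ra=O(1)$. Since
$p_\eps(0)-p(0)=O(\eps)$, integration gives our first result. \emph{Uniformly for $0\le\tau\le T$,
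that is, for all $t\ge0$, and for $r$ in any compact subset of $(0,1)$,}
\begin{equation}\label{res1}
 |p_\eps(\tau)-p(\tau)|\le C\eps,\qquad
 |\Psi_0(r,\tau)|^2=\rho(r)\,|\Phi_{p_\eps}(r/\eps-X)|^2+O(\sqrt\eps).
\end{equation}
In the original variables the error in the radius is $O(\eps b)$, which is the order of the
soliton's width.

\section{Amplification of azimuthal perturbations}

In the variables $\mathbf x=\mathbf r/\eps$ and $s$, a small perturbation $w=\Psi-\Psi_0$ obeys
\begin{equation}\label{lin}
 iw_s=-\tfrac12\Delta w+(|\Psi_0|^2+r^2-1)w+2(\Psi_0\cdot w)\Psi_0 .
\end{equation}
Let $U$ be its propagator in $L^2(d^2x)$, and $U_m$ its restriction to functions proportional to
$\cos m\varphi$, where $\varphi$ is the polar angle. The sine modes behave in the same way. A mode
with $\eps m=\mu$ has the wave number $k=\mu/W$ on the ring, so we define
\begin{equation}\label{G}
 \gamma_\mu(\tau)=\gamma\Big(\frac{\mu}{W(\tau)};p(\tau)\Big),\quad
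 \gamma_{\max}=\max_\mu\gamma_\mu,\quad
 \Gamma(\mu,\tau)=\int_0^\tau\gamma_\mu\,d\tau',\quad G=\max_\mu\Gamma(\mu,T).
\end{equation}

We divide the evolution into steps of a long but fixed duration $S$ in the fast time. On one step,
$0\le s\le S$, we freeze $p$, $X$, and $\vartheta$ at their initial values and choose a length
$\ell\gg S$. Within a step, $o(1)$ refers to the limit $\eps\to0$ followed by $\ell\to\infty$, and it
is uniform over the steps. We compare Eq.~(\ref{lin}) with the model equation
\begin{equation}\label{model}
 iw_s=\mathcal H(s)w,\qquad
 \mathcal Hw=-\tfrac12\Delta w+\mathcal Vw+2(\Psi^\flat\cdot w)\Psi^\flat .
\end{equation}
In the annulus $|x-X|\le2\ell$ we take $\Psi^\flat=\sqrt{\rho(W)}\,e^{i\vartheta}\Phi(x-X-Vs)$ and
$\mathcal V=|\Psi^\flat|^2-\rho(W)$. Elsewhere $\mathcal V=(r^2-1)_+$, and $\Psi^\flat$ is the value
of $\Psi_0$ at the beginning of the step and at the radius $\max(x,1)$.

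The coefficients of the two equations differ by $o(1)$ in $L^\infty(x\ge1)+L^2(x\le1)$. In the annulus
this follows from $z,\vartheta_s,X_s-V\to0$. Outside it, fix $r_*<1$ close to one and consider first
$r\le r_*$. There $rg\ge C^{-1}\eps x$, and $\delta$ in Eq.~(\ref{quiet}) is arbitrary. Hence the
integral of $|v_x|^2+n^2$ is $o(1)$ over every unit interval in $x\ge1$, and also over the disk
$x\le2$. By Sobolev's inequality, $v$ is close to a constant of modulus one, uniformly on each such
interval and in $L^4$ on the disk. Testing Eq.~(\ref{v}) against a bump function shows that this
constant changes by $o(1)$ during the step. For $r\ge r_*$, Eqs.~(\ref{gs}) and (\ref{quiet}) give
$\int(|\Psi_0|^2-\rho_+)^2dx\to0$, while $E=O(\eps)$ gives $\int|\partial_x\Psi_0|^2dx\le C$. So
$|\Psi_0|^2\le1-r_*^2+o(1)$ there, and it remains to let $r_*\to1$.

By Mehler's formula, the Strichartz estimates \cite{keeltao} for $-\Delta/2+\eps^2x^2$ hold on
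$[0,S]$ uniformly in $\eps$. They bound the solution in $L^\infty_sL^2_x\cap L^4_{s,x}$ by its data in
$L^2$ and its source in $L^1_sL^2_x+L^{4/3}_{s,x}$. By H\"older's inequality, the propagators of
Eqs.~(\ref{lin}) and (\ref{model}) differ by $o(1)$ as operators in $L^2$.

We estimate the model equation first in the norm
$\|w\|_\Sigma^2=\int\{|\nabla w|^2+[1+(r^2-1)_+]|w|^2\}\,d^2x$. Its coefficients, apart from
$(r^2-1)_+$, and their time derivatives are bounded. Therefore $\|w(s)\|\le e^{Cs}\|w(0)\|$, and the
identity $\frac{d}{ds}\la\mathcal Hw,w\ra=\la\mathcal H_sw,w\ra$ gives
\begin{equation}\label{Sigma}
 \max_s\|w\|_\Sigma\le C\|w(0)\|_\Sigma+C\sqrt{1+S}\,\max_s\|w\|\le C_S\|w(0)\|_\Sigma .
\end{equation}
Split $w$ by the cutoff $\chi_\ell=\chi_1((x-X)/\ell)$. Its commutator with $\Delta$ produces a source
whose $L^2$ norm is at most $C_S\ell^{-1}\|w(0)\|_\Sigma$.

Up to a source $o(1)\|w(0)\|_\Sigma$, the part $(1-\chi_\ell)w$ evolves under the time-independent
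operator $-\frac12\Delta+(r^2-1)_++2\Psi^\flat(0)\,\Psi^\flat(0)\cdot{}$. This operator is
non-negative, so the growth is at most linear in $s$, by the argument used for $k\ge k_c$ in Sec.~II.

For the mode $m$, the radial factor of $e^{-i\vartheta}\sqrt x\,\chi_\ell w$ obeys Eq.~(\ref{line})
with $k=\eps m/W$, up to the commutator and the replacement of $(m^2-1/4)/x^2$ by $k^2$. If
$k\le C_S$, the resulting source is $o(1)\|w(0)\|_\Sigma$ and Eq.~(\ref{group}) applies. If $k>C_S$,
then directly $\|\chi_\ell w\|\le Ck^{-1}\|w\|_\Sigma\le C\|w(0)\|_\Sigma$.

We insert these $L^2$ bounds into the first inequality of Eq.~(\ref{Sigma}). For any $\delta>0$, the
model propagator then has a norm of at most $C_\delta(1+S)^{3/2}e^{(\gamma+\delta/2)S}$ in $\Sigma$,
where $\gamma=\gamma_{\eps m}$. The same holds for its inverse. Conservation of $\la w,i\tilde w\ra$
for two solutions means that $U^\dagger=-iU^{-1}i$, so the bounds hold also in the dual space of
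$\Sigma$ and, by interpolation, in $L^2$. Choosing $S$ large, we obtain for one step of
Eq.~(\ref{lin}), uniformly in $m$,
\begin{equation}\label{step1}
 \|U_m^{\pm1}\|\le e^{(\gamma+\delta)S}.
\end{equation}

For $\gamma\ge4\delta$ we can say more. Put
$\hat e_\pm(s)=(\pi x)^{-1/2}e^{i\vartheta}\chi_\ell\,e_\pm(x-X-Vs)\cos m\varphi$, and define the
amplitude of the unstable mode by $A_mw=\la w,i\hat e_-(0)\ra$. The functions
$e^{\pm\gamma s}\hat e_\pm(s)$ solve Eq.~(\ref{model}) up to $o(1)$ in $\Sigma$. We repeat the above
estimate for the data $w-(A_mw)\hat e_+(0)$, using Eq.~(\ref{dich}) in place of Eq.~(\ref{group}).
It shows that the model propagator differs from the rank-one operator $e^{\gamma S}\hat e_+(S)A_m$ by
at most $C_\delta(1+S)^{3/2}$ in $\Sigma$. The backward estimate bounds the adjoint of this
difference, so we can interpolate again. Using also the conservation of $\la w,i\tilde w\ra$, we get
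\begin{equation}\label{step2}
 \|U_mw\|\le C_S|A_mw|+e^{\delta S}\|w\|,\qquad
 |A_m^+U_mw|\ge e^{\gamma S}|A_mw|-o(1)\|w\| .
\end{equation}
Here $A_m^+$ is the amplitude for the next step. Up to a sign, it differs from
$\la\,\cdot\,,i\hat e_-(S)\ra$ by $o(1)$.

We multiply the estimates (\ref{step1}) over all steps and let $\delta\to0$. \emph{For every ring,
uniformly in $m$ and in $0\le\tau'\le\tau\le T$,}
\begin{equation}\label{upper}
 \eps\ln\|U_m(\tau,\tau')^{\pm1}\|\le\int_{\tau'}^\tau\gamma_{\eps m}\,d\tau''+o(1).
\end{equation}
In particular, no perturbation grows during the whole expansion by more than $\exp[aG+o(a)]$.

For the lower bound we use invariant cones, as in hyperbolic dynamics \cite{kh}. Suppose that, on some
interval of $\tau$, each mode present in $w$ has either $\gamma\ge4\delta$ throughout or
$\gamma\le\delta$ throughout. Let $A^2=\sum(A_mw)^2$, the sum being over the modes of the first kind.
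By orthogonality of the modes, the values $w^+$ and $A^+$ after one step satisfy
\begin{equation}\label{cone0}
 \|w^+\|\le C_SA+(e^{2\delta S}+\delta_1)\|w\|,\qquad A^+\ge e^{4\delta S}A-\delta_1\|w\|,
\end{equation}
with $\delta_1=o(1)$. Take $e^{\delta S}\ge2$ and any $\Omega\ge C_S$. If $\delta_1\Omega$ is small
enough, then
\begin{equation}\label{cone}
 \|w\|\le\Omega A\quad\Longrightarrow\quad A^+\ge e^{3\delta S}A,\quad\|w^+\|\le\Omega A^+ .
\end{equation}
For a single mode inside this cone, Eq.~(\ref{step2}) gives a growth factor of at least
$e^{(\gamma-\delta)S}$ per step. Hence the bound (\ref{upper}) is attained on every closed interval
on which $\gamma_\mu>0$. Outside such an interval we use Eq.~(\ref{upper}) for $U_m^{-1}$, which
shows that no exponential factor can be lost where $\gamma_\mu=0$. \emph{Thus, if $\eps m\to\mu$ and
the moments in $[0,\tau]$ at which $\gamma_\mu>0$ form an interval, possibly empty, then}
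\begin{equation}\label{res2}
 \lim_{\eps\to0}\eps\ln\|U_m(\tau,0)\|=\Gamma(\mu,\tau).
\end{equation}

This condition is easy to check. A mode is unstable when $0<\mu<\mu_c=Wk_c$. In terms of the
conserved quantity $E_0=(\rho-V^2)W^{2/3}$, Eq.~(\ref{kc}) becomes
\[
 \mu_c^4W^{-8/3}+2\mu_c^2(2\rho W^{-2/3}-E_0W^{-4/3})=3E_0^2 .
\]
The expression in parentheses equals $(\rho+V^2)W^{-2/3}>0$, and its derivative in $W$ is
$-4W^{1/3}-\frac43V^2W^{-5/3}<0$. So $\mu_c$ increases with $W$ along a trajectory. The condition
therefore holds for all modes unless $W(\tau)$ passes through an inner turning point in $(0,T)$.

Such a passage is impossible for $V_0\ge0$. With $\zeta=W^{2/3}$, the time between two turning points
$\zeta_1<\zeta_2$ is $\frac32\int_{\zeta_1}^{\zeta_2}\zeta\,d\zeta/\sqrt{\zeta-\zeta^4-E_0}$
\cite{kst}. The radicand equals
$(\zeta-\zeta_1)(\zeta_2-\zeta)[\zeta^2+(\zeta_1+\zeta_2)\zeta+\zeta_1^2+\zeta_1\zeta_2+\zeta_2^2]$,
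and the last factor is at most $3(\zeta_1+\zeta_2)^2$. So this time is at least $\sqrt3\pi/4>T$.
\emph{For every ring that does not pass through an inner turning point, in particular for all $R_0$
and all $V_0\ge0$, the total amplification is}
\begin{equation}\label{res3}
 \sup_{t\ge0}\|U(\tau(t),0)\|=\exp[aG+o(a)],\qquad a\to\infty .
\end{equation}

\section{Noise threshold for survival of the ring}

We now return to the nonlinear equation and put $w=\Psi-\Psi_0$ for an exact solution $\Psi$. The
terms omitted in Eq.~(\ref{lin}) are bounded by $C(|\Psi_0||w|^2+|w|^3)$, and $\Psi_0$ is bounded in
$L^\infty+L^4$. On one step the same Strichartz estimates give
\begin{equation}\label{nl}
 \|w(s)-Uw(0)\|\le C_S\|w(0)\|^2\quad\text{or}\quad \|w(s)-Uw(0)\|\le C_Sc_0\|w(0)\| .
\end{equation}
The first bound, together with the existence of the solution, holds if $\|w(0)\|$ is small. The second
holds if $|w|\le c_0\le1$ throughout the step. Summing the first bound over the steps and using
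Eq.~(\ref{upper}), we find that, as long as $\|w\|$ stays small,
\begin{equation}\label{duh}
 \|w(\tau)-U(\tau,0)w(0)\|\le\max_{\tau'\le\tau}\|w(\tau')\|^2
 \exp\Big[\frac1\eps\Big(\int_{\tau'}^\tau\gamma_{\max}\,d\tau''+o(1)\Big)\Big].
\end{equation}
A mode that has already grown can seed another one that grows later. For this reason we introduce two
exponents,
\begin{equation}\label{Gpm}
 G^+=\max_{\mu,\tau}\Big[\Gamma(\mu,\tau)+\frac12\int_\tau^T\gamma_{\max}\,d\tau'\Big],\qquad
 G^-=\sup\{\Gamma(\mu,\tau):\ 2\gamma_\mu\ge\gamma_{\max}\text{ on }[0,\tau]\},
\end{equation}
where $0\le\tau\le T$. They satisfy $0<G^-\le G\le G^+$.

Let $\|w(0)\|\le e^{-\lambda/\eps}$ with $\lambda>G^+$, and take $0<\delta<\lambda-G^+$. We claim that
$\eps\ln\|w(\tau)\|\le-\delta-\frac12\int_\tau^T\gamma_{\max}$. The linear term obeys this bound with
a positive margin, by the definition of $G^+$. If the bound holds up to the moment $\tau$, then
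$\eps$ times the logarithm of the right-hand side of Eq.~(\ref{duh}) is at most
$-2\delta-\int_\tau^T\gamma_{\max}+o(1)$, which also leaves a margin. The claim follows by
continuity. The norms in $\mathbf x$ and $\mathbf r$ differ only by a factor $\eps$, so we have the
following result. \emph{For every ring, every $\lambda>G^+$, every $0<\delta<\lambda-G^+$, and all
sufficiently large $a$,}
\begin{equation}\label{survive}
 \|\psi(0)-\psi_0(0)\|_{L^2}\le e^{-\lambda a}\quad\Longrightarrow\quad
 \sup_{t\ge0}\|\psi(t)-\psi_0(t)\|_{L^2}\le e^{-\delta a}.
\end{equation}
No symmetry or smoothness of the perturbation is required.

Now let $0<\lambda<G^-$. Choose $\mu$ and $\tau_1<T$ such that $\Gamma(\mu,\tau_1)=\lambda$ and
$2\gamma_\mu\ge\gamma_{\max}$ on $[0,\tau_1]$. Put $m=\lfloor\mu/\eps\rfloor$ and
\[
 w(0)=e^{-\lambda/\eps}e^{i\vartheta}x^{-1/2}z_0(x-X)\cos m\varphi,\qquad
 z_0\in C_c^\infty,\quad\la z_0,ie_-\ra\ne0 .
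\]
By Sec.~IV, on $[0,\tau_1]$ the linear solution stays in a cone (\ref{cone}) with a fixed $\Omega$,
and its norm is $\exp\{[\Gamma(\mu,\tau)-\lambda+o(1)]/\eps\}$. Fix $\tau_2<\tau_1$ and
$0<2\delta'<\lambda-\Gamma(\mu,\tau_2)$. As long as $\eps\ln\|w\|\le\Gamma-\lambda+\delta'$, the
inequality $2\gamma_\mu\ge\gamma_{\max}$ bounds the right-hand side of Eq.~(\ref{duh}) by
$\exp\{2[\Gamma-\lambda+\delta'+o(1)]/\eps\}$. For $\tau\le\tau_2$ this is negligible compared with
the linear solution. By continuity, $w$ follows the linear solution up to $\tau_2$ with a relative
error $o(1)$.

Suppose that $|w|\le c_0$ everywhere and at all times. The function $w$ contains only the harmonics
$\cos(lm\varphi)$. Finitely many of them, including $l=1$, have $\gamma_{l\mu}(\tau_1)>0$. So there
are small $\delta,\tau_*>0$ such that, for $|\tau-\tau_1|\le\tau_*$, these harmonics have
$\gamma>4\delta$ and all others have $\gamma<\delta$. We choose $\tau_2$ in this neighborhood with
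$\lambda-\Gamma(\mu,\tau_2)<\delta\tau_*$. By the second bound in Eq.~(\ref{nl}), the nonlinear
solution satisfies Eq.~(\ref{cone0}) with $\delta_1=C_Sc_0+o(1)$. For small $c_0$, Eq.~(\ref{cone})
then gives $\|w(\tau_1+\tau_*)\|\ge e^{\delta\tau_*/\eps}$. This contradicts conservation of the
number of atoms, by which $\|w\|\le C/\eps$.

Derivatives of $w(0)$ cost only powers of $\eps$, which are absorbed by a slight increase of
$\lambda$. \emph{Thus, for every ring and every $\lambda<G^-$, there are a constant $c_0>0$ and smooth
perturbations such that, for each $N$ and all sufficiently large $a$,}
\begin{equation}\label{break}
 \|\psi(0)-\psi_0(0)\|_{H^N}\le e^{-\lambda a},\qquad
 \sup_{\mathbf r,\,t}\ b(t)\,|\psi-\psi_0|\ge c_0 .
\end{equation}
Since the amplitude of the cloud is $1/b$, the deviation reaches a fixed fraction of this amplitude.

Let us apply these formulas to deep rings. Suppose that on $[0,T]$
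\begin{equation}\label{crit}
 c^2\le\tfrac18,\qquad \mu_1:=\max\mu_c\le\tfrac54\min\mu_c .
\end{equation}
Equation~(\ref{kc}) then gives $k_c^2\ge\frac{64}{75}\rho\nu^2$, so $Y\le5/4$ in Eq.~(\ref{gamma}).
Write $\gamma_\mu=\frac14k_c^2\,Y\mathcal F(\mu/\mu_c)$ with $\mathcal F(\zeta)=2\zeta\sqrt{1-\zeta^2}$.
For $\mu>\mu_1/\sqrt2$ the rate $\gamma_\mu$ does not increase with $\mu$ at any time. For
$\mu<\mu_1/3$ we have $Y\mathcal F\le\frac54\mathcal F(\frac5{12})<0.95$, whereas
$Y\mathcal F\ge0.96$ for $\mu=0.6\mu_1$. Hence, for each $\tau$, the maximum of $\Gamma(\mu,\tau)$ is
attained in $\mu_1/3\le\mu\le\mu_1/\sqrt2$. In this range $\mathcal F\ge\mathcal F(1/3)>5/8$, so
$2\gamma_\mu\ge\gamma_{\max}$ on the whole of $[0,T]$. It follows from Eq.~(\ref{Gpm}) that
\begin{equation}\label{sharp}
 G^-=G=G^+ .
\end{equation}
\emph{Under the conditions (\ref{crit}), the threshold noise level is $\exp[-aG+o(a)]$.}

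These conditions hold, for either sign of $V_0$, whenever
\begin{equation}\label{region}
 R_0(1-R_0^2-V_0^2)^{3/2}\ge0.314 .
\end{equation}
Indeed, conservation of $H$ then gives $0.42<W<0.58$ and $c^2<0.03$. The extreme values of $\mu_c$ on
the orbit occur at the turning points, where $\mu_c=W\sqrt{1-W^2}$, so they lie between $0.381$ and
$0.473$. The region (\ref{region}) surrounds the self-similar black ring $R_0=1/2$, $V_0=0$ of
Ref.~\cite{kst}. For this ring $k_c^2=3/4$, and Eq.~(\ref{gamma}) yields
\begin{equation}
 0.208<\frac{3\pi}{32\sqrt2}\le G\le\frac{\sqrt3\,\pi}{16\sqrt2}<0.241 .
\end{equation}

\section{Conclusion}

The growth rate of the snake instability is proportional to the density, which falls as $t^{-2}$ in a
two-dimensional expansion. The instability therefore produces only a finite amplification. We have
expressed its exponent through the Newton trajectory of Ref.~\cite{kst}, and we have derived that
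trajectory from the GP equation for all times. The restriction of the particle theory to an initial
stage is thereby replaced by a condition on the initial noise, which is sharp for deep rings. The
proofs use the value of $T$ only in the discussion of turning points and in the last numerical
estimate. They therefore apply equally to a ring that remains in the trap for any fixed time $T$.

Several questions remain open. If a ring passes through an inner turning point, a mode can be unstable
during two separate intervals, and for such modes we have proved only the upper bound (\ref{upper}).
Outside the conditions (\ref{crit}), the exponent of the nonlinear threshold is located only between
$G^-$ and $G^+$. Equation~(\ref{break}) shows that the solution leaves the symmetric ring, but it does
not describe the vortices that are expected to form afterward. Finally, we have not determined the
factors in front of the exponentials, which would be needed for a quantitative comparison with clouds
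of moderate size.

\end{document}
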